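\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\cE{{\mathscr E}}
\def\cF{{\mathscr F}}
\def\cK{{\mathscr K}}
\def\cO{{\mathscr O}}
\def\cP{{\mathscr P}}
\def\ep{\varepsilon}
\def\tL{\widetilde L}
\def\tA{\widetilde A}
\def\Sym{\operatorname{Sym}}
\def\sym{\operatorname{sym}}
\def\Res{\operatorname{Res}}
\def\rk{\operatorname{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title{A Gieseker--Petri theorem for quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a general complex curve, when $0\le\rho<r-2$, the scheme of pairs consisting of a $\mathfrak g^r_d$ and a quadric containing its image is smooth of the expected dimension or empty. Consequently the locus where quadratic multiplication fails to have maximal rank is normal and Cohen--Macaulay, and each of its components has the dimension predicted by the strong maximal rank conjecture of Aprodu and Farkas. There are no exceptional triples $(g,r,d)$. We deduce a result on multiplication in higher degrees.
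\end{abstract}
\maketitle

\section{Introduction}

The strong maximal rank conjecture of Aprodu and Farkas \cite[Conj.~5.4]{AF} concerns the equations of \emph{every} $\mathfrak g^r_d$ on a general curve $C$ of genus $g$. For quadrics, and for Brill--Noether number $0\le\rho<r-2$, it predicts that
$$\mu:\Sym^2H^0(C,L)\to H^0(C,L^2)$$
drops rank in the expected determinantal codimension on $W^r_d(C)$. It has been a principal target of the theory of linked linear series, whose basic flatness and Cohen--Macaulayness properties are due to Helm and Osserman \cite{HO}. That theory gave the cases $(g,r,d)=(22,6,25)$ and $(23,6,26)$ in \cite{LOTZ}. The same two cases were proved tropically by Farkas, Jensen and Payne \cite{FJP}, in the course of showing that $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$ are of general type.

We prove an infinitesimal statement which is related to this conjecture as the Gieseker--Petri theorem is to the Brill--Noether theorem. For every $(g,r,d)$ with $0\le\rho<r-2$, the equations expressing that a linear series lies on a quadric are transverse at all of their solutions (Theorem \ref{petri}). In particular every nondegenerate map of degree $d$ from $C$ to a smooth quadric in $\PP^r$ is unobstructed. The dimension statement of the conjecture for quadrics follows in all cases, together with normality and Cohen--Macaulayness of the degeneracy loci (Theorem \ref{smrc}). When $\binom{r+2}2\ge 2d+1-g$, we also find that every $\mathfrak g^r_d$ is $n$-normal for all $n\ge3$ (Theorem \ref{higher}).

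The proof is a local calculation near a rational curve with $g$ cusps (Theorem \ref{calc}). Such a curve does not itself have maximal rank in general: $\bigwedge^2H^0(\omega\otimes L^{-1})$ injects into the dual of the cokernel of $\mu$. We study how this defect disappears when the cusps are smoothed at a scale $\ep$. A quadric is regarded as a section on the square of the curve, and is examined at distance $\ep$ from the diagonal. Its limit there is a finite list of polynomials on $\PP^1$. A failure of transversality produces many such lists, and then imposes more linear conditions on them than they can satisfy.

Maximal rank for the \emph{general} series is due to Ballico \cite{Ba} and Jensen--Payne \cite{JP} for quadrics, and to Larson \cite{La} in all degrees. Besides the two cases above, results covering every series include those of Green--Lazarsfeld \cite{GL} for $h^1(L)\le1$, Teixidor \cite{Te} for $d\le g+1$, Bakker--Farkas \cite{BF} for $r=4$, $d=g+2$ and odd $g\ge11$, and \cite{FJP13} for $(13,5,16)$. Robu \cite{Ro} treats $r=3$ and finds components of the expected dimension in other ranges, and Lian \cite{Li} determines when \emph{some} unobstructed nondegenerate map to a smooth quadric exists. We do not address whether the degeneracy locus is nonempty when its expected dimension is nonnegative (see \cite{CGZ}), nor the conjecture in degrees $n\ge3$ outside the range of Theorem \ref{higher}.

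Several ingredients are borrowed. Cuspidal curves and the Pl\"ucker formula are used as by Eisenbud and Harris \cite{EH}, and combining generic smoothness with higher Petri maps goes back to Arbarello and Cornalba \cite{AC}. The rank two bundle in Lemma \ref{poles} comes from the extension construction of \cite{GL}, and the bound proved there is modelled on Feyzbakhsh's bounds for curves on K3 surfaces \cite{Fe}. Lemma \ref{support} adapts Farkas's method of colliding secant points \cite{Fa}. The defect on cuspidal curves reflects Wahl's obstruction \cite{Wa}; for K3 sections of genus $10$ it was found by Farkas and Popa \cite{FP}.

\section{Review of the multiplication map}

We work over $\CC$.

\begin{notn}
Put
$$a=r+1,\quad s=g-d+r,\quad \chi=a-s,\quad \rho=g-as,\quad \Delta=\tbinom{a+1}2-(g+2\chi-1).$$
We assume throughout that $0\le\rho\le a-4$, which forces $s\ge0$. With $N=(\chi-1)(\chi-2)/2$, one has
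\begin{equation}\label{num}
\Delta+\rho=N-\tbinom s2=\tfrac12(a-2)(2\chi-a-1).
\end{equation}
\end{notn}

If $s=0$ then $d\ge2g+1$, so every $L$ is projectively normal by Castelnuovo's theorem, and all of our theorems are immediate. We therefore assume $s\ge1$, so that $g\ge4$.

By the Brill--Noether and Gieseker--Petri theorems \cite{EH,Gi}, on a general curve $W^r_d(C)$ is smooth of dimension $\rho$, and each $L$ in it is base point free with $h^0(L)=a$ and $H^1(L^2)=0$. Thus $\mu$ is a map of vector bundles on $W^r_d(C)$, and $\Delta$ is the rank of its source minus the rank of its target.

\begin{defn}
Let $\mu:\cE\to\cF$ be a map of vector bundles on a smooth space $Y$. It is {\bf transverse} at $y$ if, for all nonzero $q\in\ker\mu_y$ and $e\in\ker\mu_y^*$, the covector $\langle e,(d\mu)q\rangle\in T_y^*Y$ is nonzero.
\end{defn}

This covector is independent of the trivializations used to compute it. Failure of transversality is a closed condition, and it is preserved by pullback to another smooth space.

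\begin{lem}\label{trans}
Let $\Delta=\rk\cE-\rk\cF$.
\begin{itemize}
\item[(i)] The map $\mu$ is transverse at $y$ if and only if the zero scheme $\PP(\ker\mu)\subseteq\PP(\cE)$ is smooth of dimension $\dim Y+\Delta-1$ at all points over $y$.
\item[(ii)] If $\mu$ fails to have maximal rank along a subvariety of codimension $c\le|\Delta|$, then it is nowhere transverse along that subvariety.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is the Jacobian criterion. In (ii), at a general point the covectors $\langle e,(d\mu)q\rangle$ lie in the $c$-dimensional conormal space. Both $\ker\mu_y$ and $\ker\mu_y^*$ are nonzero, and one of them has dimension greater than $c$.
\end{proof}

The next two results are needed only for Theorem \ref{higher}.

\begin{thm}[{\cite[Thm.~4.e.1]{Gr}}]\label{green}
Let $L_1,L_2$ be line bundles on a smooth curve, and let $V'\subseteq H^0(L_1)$ be base point free. If $h^1(L_2\otimes L_1^{-1})\le\dim V'-2$, then $V'\otimes H^0(L_2)\to H^0(L_1\otimes L_2)$ is surjective.
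\end{thm}

\begin{thm}[{\cite[Thm.~0.1]{Fa}}]\label{farkas}
If an effective divisor of degree $\tau$ imposes $n<\min(\tau,a)$ conditions on a $\mathfrak g^r_d$ on a general curve, then $(a-n)(\tau-n)\le\rho+\tau$.
\end{thm}

We will twice use the following elementary inequality:
\begin{equation}\label{elem}
(a-n)(\tau-n)-\tau\ge a-3>\rho\qquad\text{if }\tau\ge1,\quad 0\le2n\le\tau,\quad a-n\ge3.
\end{equation}
It is clear for $n=0$, and for $n\ge1$ the left side is at least $n(a-2-n)$.

\section{Linear series on cuspidal curves}

\begin{notn}\label{cusp}
Choose $g$ points of $\PP^1$ whose coordinates are algebraically independent over $\QQ$, and partition them into sets $Z$ and $T$. Let $X_0$ be the curve with ordinary cusps at $Z$, marked at $T$, and put $g'=|Z|$. Let $L_0$ be a line bundle on $X_0$ with $\chi(L_0)=\chi$ and $h^0(L_0)\ge a$. Put $A_0=\omega_{X_0}\otimes L_0^{-1}$, $V_0=H^0(L_0)$ and $W_0=H^0(A_0)$.

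Let $\tL,\tA$ be the pullbacks of $L_0,A_0$ to $\PP^1$, twisted by $-Z$. They have degrees $\chi-1$ and $-\chi-1$, and their product is the canonical bundle $K$ of $\PP^1$.
\end{notn}

The marked points will record the cusps at which a limit of line bundles is not locally free. At each point we use a local coordinate $z$ and local trivializations. At a cusp the complete local ring is $O_0=\CC[[z^2,z^3]]$, and sections of $L_0$ or $A_0$, written in frames of $\tL$ or $\tA$, lie in $z^{-1}O_0$. We regard tensors of sections as sections on the square of the curve. For $\xi\in\bigwedge^2W_0$ and $p\in Z$, let $\xi_p$ be the coefficient of $z_1^2-z_2^2$ in the expansion of $\xi$ at $(p,p)$, in a frame of $A_0$.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] We have $\dim V_0=a$, $\dim W_0=s$ and $|T|\le\rho$.
\item[(ii)] If an element of $O_0\widehat\otimes O_0$ vanishes to order $j\ge2$ along $z_1=z_2$, its coefficient of $(z_1-z_2)^j$ is divisible by $z^2$.
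\item[(iii)] No nonzero element of $V_0\otimes W_0$ vanishes to order two along the diagonal.
\item[(iv)] If $\chi\ge0$ and $0\ne\xi\in\bigwedge^2W_0$, then $\xi_p\ne0$ for at least $2\chi+4$ cusps $p$.
\end{itemize}
\end{lem}

\begin{proof}
An $n$-dimensional subspace of $V_0$, viewed as a space of polynomials, has a Wronskian of degree $n(\chi+g'-n)$, vanishing to order at least $n-1$ at each cusp. So $n(n-\chi)\le g'$. Taking $n=a$ and $n=a+1$ gives (i).

A homogeneous element of $O_0\widehat\otimes O_0$ of degree $n\ge3$ has at most $n-1$ monomials, so by Vandermonde it vanishes to order at most $n-2$ along the diagonal. In degree at most $2$ the order is at most $1$. This gives (ii).

By (ii), a tensor vanishing to order exactly $j\ge2$ gives a nonzero regular section of $\tL\otimes\tA\otimes K^j$ in case (iii), and of $\tA^2\otimes K^j$ in case (iv). Both bundles have negative degree. This proves (iii), and shows that $\xi$ vanishes to order exactly one. Its leading coefficient is then a rational section of $\tA^2\otimes K=\cO(-2\chi-4)$ whose only poles are simple poles at the cusps with $\xi_p\ne0$.
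\end{proof}

In the presence of marked points we enlarge the multiplication map to
\begin{equation}\label{mu}
\mu:\Sym^2V_0\to\cF_0=H^0(L_0^2)\oplus\CC^T,\qquad B\mapsto\big(B(z,z),(\partial_1\partial_2B(p,p))_{p\in T}\big).
\end{equation}
For $\chi\ge1$ the target has dimension $g+2\chi-1$. By Serre duality, every $e\in\cF_0^*$ has a {\bf representation}
\begin{equation}\label{rep}
e(\mu B)=\sum_p\Res_p\big(h_pB(z,z)\big)+\sum_{p\in T}\alpha_p\,\partial_1\partial_2B(p,p).
\end{equation}
Here $\alpha$ is the restriction of $e$ to $\CC^T$, and the $h_p$ are finitely many Laurent series representing a class in $H^1(A_0\otimes L_0^{-1})$. We measure their poles in the pullback $\tA\otimes\tL^{-1}=\cO(-2\chi)$. Put $E_0=\ker\mu^*\subseteq\cF_0^*$.

The next two lemmas show that an element of $E_0$ has few poles and involves many cusps.

\begin{lem}\label{poles}
Suppose that $a\le2\chi$. Put $t_0=3$ if $\rho\le2\chi-5$. Otherwise assume that $T$ is empty, and put $t_0=4$. Let $T_1$ be the set of $p\in T$ for which $\alpha_p$ is not identically zero on $E_0$.

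Then every $e\in E_0$ has a representation with poles bounded by $D+2T_1$, where $D$ is effective and $\deg D+|T_1|\le t_0$. If $\chi\ge7$, a single $D$ works for all $e$, and the representation is unique up to regular local sections of $A_0\otimes L_0^{-1}$.
\end{lem}

\begin{proof}
The existence of $D$ is a closed condition on $e$, so we may suppose $\alpha_p\ne0$ for all $p\in T_1$. Put
\begin{equation}\label{kappa}
\kappa_p(f)=h_pf+\alpha_p\,(\partial f)(p)\,dz/z^2,
\end{equation}
with $\alpha_p=0$ for $p\notin T$. Let $H$ be the space of pairs $(f,\psi)$, where $f\in V_0$ and $\psi$ is a rational section of $A_0$ such that $\psi-\kappa_p(f)$ is regular at $p$ for all $p$. Since $e\in E_0$, Serre duality gives $\dim H=a+s$.

Define a rank two bundle $G$ on $\PP^1$ by taking, in the local coordinates $(f,\psi-h_pf)$, the lattice $\tL(-T_1)\oplus\tA(T_1)$. It is the extension of $\tL(-T_1)$ by $\tA(T_1)$ with class $(h_p)$. Write $G=\cO(m-1)\oplus\cO(-m-1)$ with $m\ge0$. Elements of $H$ are regular sections of $G$ away from $Z\cup T_1$. At each point of $Z\cup T_1$, both of their coordinates lie in $z^{-1}O_0$ in a suitable frame. At $p\in T_1$ such a frame is $(z,0),(z^2,\alpha_p/z)$.

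Filter $H$ by order of vanishing at the generic point, and let $G_j\subseteq G$ be the subbundle of leading coefficients in order $j$. Differentiation gives $G_{j+1}\subseteq G_j$. So there are $k_1\ge k_2$ with $k_1+k_2=a+s$ such that $G_j=G$ for $j<k_2$, and $G_j$ is a fixed line subbundle $G'$ for $k_2\le j<k_1$. The determinant of the filtration is a nonzero rational section of
$$(\det G)^{k_2}\otimes (G')^{k_1-k_2}\otimes K^{\binom{k_1}2+\binom{k_2}2}.$$
Near any point, order the frame so that the first coordinate is nonzero on $G'$. Up to a unit, the section is then the determinant formed from the derivatives of order $<k_1$ of the first coordinate and of order $<k_2$ of the second. This is a sum of products of two Wronskians, and a Wronskian of elements of $z^{-1}O_0$ has at most a simple pole. The section therefore has at most $2g$ poles. Since $\deg G'\le m-1$, we get
$$k_1^2+k_2^2-m(k_1-k_2)\le2g.$$
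Completing the square in $k_1-k_2$ gives $(a+s)^2\le4g+m^2$, that is, $m^2\ge\chi^2-4\rho$. As $\rho\le a-4\le2\chi-4$, it follows in both cases that $m\ge\chi-t_0$.

By Lemma \ref{basic}(i) we have $|T_1|<\chi+m$, so $\cO(m-1)$ does not map into $\tA(T_1)$. Its image in $\tL(-T_1)$ is thus $\tL(-T_1-D)$, with $\deg D+|T_1|=\chi-m\le t_0$. The extension splits over this subsheaf, which gives the desired representation.

A representation with prescribed polar divisor of degree less than $2\chi$ is unique in the stated sense. When $\chi\ge7$ this applies to $D+D'+D''+2T_1$ for any three divisors as above. So the minimal divisor of a general combination of two elements of $E_0$ is the maximum of their minimal divisors. A minimal divisor of largest degree therefore works for all $e$.
\end{proof}

\begin{lem}\label{support}
Let $0\ne e\in E_0$. Suppose that $\alpha$ is supported in a subset $T_1\subseteq T$, and that $e$ has a representation with poles bounded by $D+2T_1$, with $D$ effective. Put $t=\deg D+|T_1|$, and let $S$ be the set of cusps $p\notin D$ with $h_p\notin O_0$. Then $|S|+2t\ge2a$.
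\end{lem}

\begin{proof}
The term of \eqref{rep} at $p$ is a symmetric bilinear form on local sections of $L_0$. Let $\tau_p$ be its rank, let $P$ be the set where $\tau_p>0$, and put $\tau=\sum\tau_p\ge1$. The radical of the form is an $O_0$-submodule of $\CC[[z]]$, say of colength $l$. Its set of vanishing orders is therefore $\{l,l+1,\dots\}$ or $\{l-1,l+1,l+2,\dots\}$. The second case can occur only on $Z\cup T$.

Put $\lambda_p=1$ if $p\in P\setminus(Z\cup T)$, or if $p$ is a cusp where the second case occurs. Put $\lambda_p=0$ otherwise, and let $\lambda=\sum\lambda_p\le\tau$. If $D$ has multiplicity $i$ at $p$, the radical contains $z^{i+2}\CC[[z]]$ for $p\in Z\cup T_1$, and $z^i\CC[[z]]$ for other $p$. In particular $\tau_p+\lambda_p\le i+1$ at a cusp. Summing over all points gives $\tau+\lambda\le|S|+2t$.

Let $V'\subseteq V_0$ consist of the sections lying in every radical, with codimension $n$ and dimension $a'=a-n$. The space $V_0/V'$ is isotropic for a nondegenerate form of rank $\tau$, so $2n\le\tau$. We claim that
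\begin{equation}\label{sec}
a'(\tau-n)\le\rho+\lambda.
\end{equation}
Given this, \eqref{elem} shows that $a'\le2$. If $a'=0$, then $\tau\ge2a$. If $a'=1$, then $\tau\ge2a-2$ and $\lambda\ge3$. If $a'=2$, then $\tau\ge2a-4$ and $\lambda\ge a\ge4$. In each case $\tau+\lambda\ge2a$, as required.

To prove \eqref{sec}, discard at most $|P\setminus(Z\cup T)|$ of the cusps outside $P$ so that the remaining ones are algebraically independent over $\QQ(P)$. Choose a nontrivial valuation of $\CC$, trivial on $\QQ(P)$, which gives all the remaining ones the same negative value. After rescaling the coordinate, $P$ specializes to $0$ and those cusps do not. Let $m$ be the total number of cusps specializing to $0$, and let $\overline V'\subseteq\overline V$ be the limits of $V'\subseteq V_0$ as spaces of polynomials.

The Wronskian of $V_0$ has degree $(a-1)g'+\rho-|T|$. So the ramification weight of $\overline V$ at $0$ is at most $(a-1)m+\rho-|T|$. Every $n$-dimensional subspace of $\overline V$ lifts to $V_0$, and hence has weight at least $(n-1)m$ at $0$. The largest $a'$ ramification indices of $\overline V$ therefore sum to at most $a'm+\rho-|T|$, and the weight of $\overline V'$ is at most
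$$a'n+a'm+\rho-|T|.$$
On the other hand, $V'$ has weight at least $a'l$ at $p\in P$, or $a'l-1$ in the second case above. Here $l=\tau_p+1$ at a cusp and $l=\tau_p$ elsewhere. At a discarded cusp it has weight at least $a'-1$. So the weight of $\overline V'$ is at least $a'\tau+a'm-\lambda-|T|$, and \eqref{sec} follows.
\end{proof}

\section{Smoothing a cusp}

\begin{notn}
Let $\Gamma=\CC[u,v]$ and $O=\Gamma[x,y]/(y^2-x^3-ux-v)$, where $x,y,u,v$ have weights $2,3,4,6$. Put $z=y/x$ and $\omega=dx/y$. Solving for $x=z^2-uz^{-2}-vz^{-4}+\cdots$ expands every element of $O$ in decreasing powers of $z$. We write $\Res$ for the coefficient of $dz/z$; it vanishes on $O\omega$.

With $z_1=\sigma+\eta/2$ and $z_2=\sigma-\eta/2$, expand $F\in O\otimes_\Gamma O$ as
$$F=\sum_{j\ge0}F_j(\sigma)\eta^j=\sum_{i,j}F_{ij}\sigma^i\eta^j.$$
A $\Gamma$-linear functional has {\bf weight} $n$ if it lowers weights by $n$. Thus $F\mapsto F_{ij}$ has weight $i+j$. We also use the functionals
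$$\nu_u(f\otimes f')=\Res(f'\,\partial_uf\,\omega),\quad \nu_v(f\otimes f')=\Res(f'\,\partial_vf\,\omega),\quad \varrho(f\otimes f')=\tfrac18\Res\Big(f'\omega\int f\omega\Big),$$
where derivatives are taken at fixed $z$. They have weights $5$, $7$ and $2$. The first two vanish on the square of the diagonal ideal $I$. The third is antisymmetric, and $\varrho(x_1-x_2)=1$.
\end{notn}

\begin{lem}\label{basis}
The symmetric part of $O\otimes_\Gamma O$ has a homogeneous $\Gamma$-basis dual to the functionals
$$F_{i0}\ \ (i=0,2,3,\dots),\qquad F_{ij}\ \ (i\ge2,\ j\ge2\text{ even}).$$
The antisymmetric part has a homogeneous basis dual to
$$F_{i1}\ \ (i\ge1),\qquad\nu_u,\ \nu_v,\qquad F_{ij}\ \ \big(i\ge2,\ j\ge3\text{ odd},\ (i,j)\ne(2,3),(2,5)\big).$$
\end{lem}

\begin{proof}
By the graded Nakayama lemma we may set $u=v=0$. In weight $n\ge3$ the two parts have dimensions $\lfloor n/2\rfloor$ and $\lceil n/2\rceil-1$. These are the numbers of functionals listed, and weights $n\le2$ are clear. It remains to see that the functionals have no common kernel. For the symmetric part this is Lemma \ref{basic}(ii).

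The antisymmetric part surjects onto $I/I^2=\Omega$, and the $F_{i1}$ are coordinates on $\Omega$ modulo torsion. The torsion is spanned by $\theta=2x\,dy-3y\,dx$ and $x\theta$, of weights $5$ and $7$. We have $\partial_u(x,y)=-(z^{-2},z^{-1})$ and $\partial_v(x,y)=-(z^{-4},z^{-3})$, from which $\nu_u(\theta)\neq0$ and $\nu_v(x\theta)\ne0$. So a common zero lies in $I^2$. The antisymmetric part of $I^2$ is zero in weight $5$. In weight $7$ it is spanned by $(x_1-x_2)^2(y_1-y_2)$, which has $F_{43}\ne0$. Lemma \ref{basic}(ii) handles the other weights.
\end{proof}

The same argument shows that the $F_{i0}$ in the list are coordinates on $O$, and that the $F_{i1},\nu_u,\nu_v$ are coordinates on $I/I^2$.

A functional of weight $n$ on either part is a possibly infinite combination of the listed functionals, in which one of weight $n'$ has a coefficient in $\Gamma$ of weight $n'-n$. For $k\ge3$, let $-\lambda_k$ and $-\lambda_k'$ be the coefficients of $F_{2,2k+1}$ in $F_{23}$ and $F_{25}$. For $k\ge1$, let $\gamma_k$ be the coefficient of $F_{2,2k}$ in $F\mapsto\varrho((x_1-x_2)F)$. These have weights $2k-2$, $2k-4$ and $2k+2$. For a finite sequence $b=(b_k)_{k\ge1}$, put
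$$\ell(b)=b_1+\sum_{k\ge3}\lambda_kb_k,\qquad\ell'(b)=b_2+\sum_{k\ge3}\lambda'_kb_k,\qquad\gamma(b)=\sum_{k\ge1}\gamma_kb_k.$$

\begin{lem}\label{bern}
We have $(\lambda_k,\lambda_k')\ne(0,0)$ for $k\ge3$, and $\gamma_k\ne0$ for $k\ge1$.
\end{lem}

\begin{proof}
Let $F$ be the basis element dual to $F_{2j}$, where either $j=2k$, or $j=2k+1$ and $\lambda_k=\lambda_k'=0$. Then $F$ is $\sigma^2\eta^j$ plus terms of lower degree in $\sigma$. It lies in $I$, and in $I^2$ if $j$ is odd.

Specialize $(u,v)$ to the nodal cubic obtained by gluing the points $\zeta=\pm\frac12$ of an affine line, where $\zeta=z+O(1/z)$. Then $F$ becomes a polynomial in $\zeta_1,\zeta_2$. By its symmetry and the parity of its weight, it is even in $\zeta_1+\zeta_2$. Hence
$$F=\zeta_1\zeta_2(\zeta_1-\zeta_2)^j+n(\zeta_1-\zeta_2)$$
for some polynomial $n$. The gluing condition $F(\zeta,\frac12)=F(\zeta,-\frac12)$ says that $n(w+1)-n(w)=\frac12(w+\frac12)((w+1)^j+w^j)$. In terms of Bernoulli polynomials, the solution is
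$$n(w)=\frac{\mathrm B_{j+2}(w)-\mathrm B_{j+2}(0)}{j+2}+\frac{w^{j+1}}2-\frac{w^j}4.$$
For odd $j$ this gives $n'(0)=\mathrm B_{j+1}(0)\ne0$, contradicting $F\in I^2$. For even $j$, we have $\omega=2d\zeta/(\zeta^2-\frac14)$, and summing the residues at $\pm\frac12$ gives
$$\gamma_k=\varrho((x_1-x_2)F)=\int_{-1/2}^{1/2}F(\zeta,\tfrac12)\,d\zeta=-\frac{\mathrm B_{j+2}(0)}{j+2}\ne0$$
at the chosen value of $(u,v)$.
\end{proof}

Now let $R=\CC[[\pi]]$ with its absolute value, and let $0\ne\ep\in\pi R$. Specialize to $u\in\ep^4R$ and $v\in\ep^6R$, and evaluate $\ell,\ell',\gamma$ at the residues $(\bar u,\bar v)$ of $(u/\ep^4,v/\ep^6)$. The completion $\widehat O$ of $O\otimes_\Gamma R$ at the cusp embeds in $R\{\!\{z\}\!\}=\varprojlim(R/\pi^n)((z))$. The functionals above, and the relations among them, extend by continuity.

\begin{defn}
For $F=\sum F_j\eta^j\in R\{\!\{\sigma\}\!\}[[\eta]][1/\pi]$, let $|F_j|$ be the largest absolute value of a coefficient of $F_j$, and put
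$$\|F\|=\max_j|\ep|^{\max(j,2)}|F_j|,\qquad\|F\|_-=\max_j|\ep|^{\max(j,3)}|F_j|.$$
Thus $\|\eta F\|_-=|\ep|\,\|F\|$. Put $F^-(z_1,z_2)=F(z_1,z_2)-F(z_2,z_1)$.

We call $F$ {\bf thin} if $|F_0|,|F_1|<|\ep|^{-2}$. For thin $F$ with $\|F\|\le1$, and for thin antisymmetric $F$ with $\|F\|_-\le|\ep|$, respectively, define the {\bf symbols}
$$\sym F=\sum_{j\ge2}(\ep^jF_j\bmod\pi)\,\eta^j,\qquad\sym_-F=\sum_{j\ge3}(\ep^{j-1}F_j\bmod\pi)\,\eta^j.$$
\end{defn}

The symbols vanish exactly when $\|F\|<1$, respectively $\|F\|_-<|\ep|$. A change of coordinate multiplies $\eta$ by a unit. So the norms do not depend on coordinates or trivializations, and the coefficient of $\eta^j$ in a symbol transforms as a $j$-differential. Expanding in $(z_2,\eta)$ in place of $(\sigma,\eta)$ gives the same norms and symbols.

For $F\in(\widehat O\widehat\otimes\widehat O)[1/\pi]$ we will consider the condition
\begin{equation}\label{nu}
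|\nu_u(F)|<|\ep|^{-2},\qquad|\nu_v(F)|<|\ep|^{-4}.
\end{equation}
A thin symmetric $F$ satisfies it, since $F\equiv\frac12(F_0\otimes1+1\otimes F_0)$ modulo $I^2$. So for thin $F$ the condition passes to $F^-$.

\begin{lem}\label{local}
Let $F\in(\widehat O\widehat\otimes\widehat O)[1/\pi]$ be thin and satisfy \eqref{nu}.
\begin{itemize}
\item[(i)] If $\|F\|\le1$, then $\sym F$ is divisible by $\sigma^2$.
\item[(ii)] If $F$ is antisymmetric and $\|F\|_-\le|\ep|$, then $\sym_-F$ is divisible by $\sigma^2$. Its coefficients $b_k$ of $\sigma^2\eta^{2k+1}$ satisfy $\ell(b)=\ell'(b)=0$.
\item[(iii)] Suppose that $F$ is symmetric, $\|F\|\le1$ and $|F_0|\le|\ep|^2$. Let $b_k$ be the coefficient of $\sigma^2\eta^{2k}$ in $\sym F$. Let $\xi\in\widehat O\widehat\otimes\widehat O$ be antisymmetric, with coefficient $\xi_p$ of $x_1-x_2$ modulo $\pi$. Then
$$\ep^{-2}\varrho(F\xi)\equiv\xi_p\big(\ep^{-2}F_{00}+\gamma(b)\big)\pmod\pi.$$
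\end{itemize}
\end{lem}

\begin{proof}
We expand each functional by Lemma \ref{basis}, and use that an element of $\Gamma$ of weight $n$ specializes into $\ep^nR$.

For (ii), consider $\ep^{j-1}F_{ij}$ with $i\le2$ and $j\ge3$. The terms in $F_{i'1}$ have absolute value less than $1$ by thinness. So do the terms in $\nu_u,\nu_v$, by \eqref{nu}. A term in $F_{i'j'}$ with $i'\ge2$ and $j'\ge3$ has absolute value at most $|\ep|^{i'-i}$. Modulo $\pi$, therefore, nothing survives when $i\le1$, and only the terms with $i'=2$ survive when $i=2$. Taking $(i,j)=(2,3)$ and $(2,5)$ gives the two equations.

The same estimate applied to $\ep^jF_{ij}$ proves (i) for the symmetric part of $F$. For the antisymmetric part, apply (ii) to $\ep F^-$.

For (iii), we may take $\xi$ homogeneous of weight $l\ge2$. In $\ep^{-2}\varrho(F\xi)$ the term in $F_{i0}$ has absolute value at most $|\ep|^{i+l-2}$. The term in $F_{ij}$ with $i,j\ge2$ has absolute value at most $|\ep|^{i+l-4}$. Only the asserted terms survive.
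\end{proof}

\section{The main calculation}

Let $J$ be the miniversal deformation space of the triple $(X_0,T,L_0)$ of Notation \ref{cusp}. It is a smooth analytic germ of dimension $4g'-3+|T|$. Near each cusp $p$ the family has the form $y^2=x^3+u_px+v_p$, and the functions $u_p,v_p$ are part of a coordinate system on $J$.

Let $Y\subseteq J$ be the locus where $h^0=a$. It is cut out by $as$ equations, whose differentials are given by the Petri pairing with $V_0\otimes W_0$. An element of $V_0\otimes W_0$ which pairs to zero with all locally trivial deformations vanishes to order two along the diagonal. So by Lemma \ref{basic}(iii), $Y$ is smooth of codimension $as$, and the $u_p,v_p$ are part of a coordinate system on $Y$. For $\chi\ge1$, \eqref{mu} extends to a map of vector bundles $\mu:\Sym^2V\to\cF$ on $Y$. We fix trivializations of these bundles.

\begin{thm}\label{calc}
Let $\Sigma\subseteq Y$ be an irreducible germ of codimension $c\le a-4$.
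\begin{itemize}
\item[(i)] If $a>2\chi$, then $\Sym^2H^0(L)\to H^0(L^2)$ is injective at a general point of $\Sigma$.
\item[(ii)] If $a\le2\chi$, and either $\rho\le2\chi-5$ or $T$ is empty, then $\mu$ is transverse at a general point of $\Sigma$.
\end{itemize}
\end{thm}

\begin{proof}
Suppose that the assertion fails.

\smallskip
\emph{Step 1: a family of arcs.} Give the coordinates $v_p$ on $Y$ weight $6$, and all other coordinates weight $4$. Write $y_i$ for the coordinates and $w_i$ for their weights. The weighted tangent cone of $\Sigma$ has pure dimension $n=\dim\Sigma$. Take the deformation of $\Sigma$ to this cone, with parameter $\ep$. Pass to a normal, proper, generically finite cover on which the offending $q$, and in case (ii) the offending $e$, can be chosen.

Near a general point of a divisor dominating a component of the cone, we obtain a polydisc with coordinates $\pi,t_1,\dots,t_n$ and a map from it to $\Sigma$, with the following properties.
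\begin{itemize}
\item The function $\ep$ is a power of $\pi$. The functions $y_i/\ep^{w_i}$ are holomorphic, and they define an immersion of $\{\pi=0\}$.
\item There is a nowhere zero section $q$ of $\Sym^2V$ with $q(z,z)=0$.
\item In case (ii), $\mu q=0$, and there is a nowhere zero section $e$ of $\cF^*$ with $\mu^*e=0$ and $\langle e,(d\mu)q\rangle=0$.
\end{itemize}
Fixing general values of the $t_i$ and completing, we get a curve $X$ over $R=\CC[[\pi]]$ with special fiber $X_0$. It carries line bundles $L$ and $A=\omega_{X/R}\otimes L^{-1}$, whose modules of sections $V,W$ are free and reduce to $V_0,W_0$. Each cusp $p$ is of the kind considered in Lemma \ref{local}. We write $\ell_p,\ell_p',\gamma_p$ for the corresponding linear forms, which depend on $(\bar u_p,\bar v_p)$.

\smallskip
\emph{Step 2: symbols of quadrics.} Since $X_0$ is integral, the norm $\|B\|$ of $B\in\Sym^2V[1/\pi]$ is the same at all points. Suppose that $\|B\|\le1$ and $|B_0|\le|\ep|^2$. By Lemma \ref{local}(i), the symbol of $B$ is $b=\sum_{k\ge1}b_k\eta^{2k}$, with
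$$b_k\in H^0(\PP^1,\tL^2\otimes K^{2k})=H^0(\PP^1,\cO(2\chi-2-4k)).$$
A suitable multiple of $q$ has nonzero symbol, so $\chi\ge3$. The space of all sequences $(b_k)$ then has dimension $(2\chi-5)+(2\chi-9)+\cdots=N$.

For global sections $\omega_1,\omega_2$ of $\omega_{X/R}$ we have the bilinear relation
$$\sum_{p\in Z}\Res_p\Big(\omega_2\int\omega_1\Big)=0.$$
Indeed, modulo any power of $\pi$, replacing each cusp by the formal disc with coordinate $z$ turns $X$ into a projective line. On it $\omega_1$ has no residues and so is exact, and the residue theorem applies.

Lift $\xi\in\bigwedge^2W_0$ to $\bigwedge^2W$ and apply this relation to $B\xi$. Lemma \ref{local}(iii) gives
\begin{equation}\label{riem}
e_\xi\big(\ep^{-2}B_0\bmod\pi\big)+\sum_{p\in Z}\xi_p\,\gamma_p(b(p))=0,\qquad\text{where }e_\xi(f)=\sum_{p\in Z}\xi_pf(p).
\end{equation}

We can now prove (i). Taking $B$ to be a multiple of $q$, we find $b\ne0$ with $\sum\xi_p\gamma_p(b(p))=0$ for all $\xi$. A fixed $b\ne0$ vanishes at no more than $2\chi-6$ points. By Lemma \ref{basic}(iv) we may choose $\binom s2$ cusps with $b(p)\ne0$ at which the $\xi_p$ are independent linear forms. At these cusps $\gamma_p(b(p))$ is a nonconstant polynomial in $(\bar u_p,\bar v_p)$, by Lemma \ref{bern}. So the equations have codimension $\binom s2$ in the space of all $(\bar u_p,\bar v_p)_{p\in Z}$. Letting $b$ vary in $\PP^{N-1}$ and using \eqref{num}, we get
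$$c\ge\tbinom s2-N+1\ge a-1.$$
This is a contradiction. From now on we are in case (ii).

\smallskip
\emph{Step 3: a space of approximate relations.} The reduction $\bar e$ of $e$ lies in $E_0$. Apply Lemma \ref{poles} to it, with $D$ minimal, and let $t\le t_0$ and $S$ be as in Lemma \ref{support}. Put $w=|S|$, so that
\begin{equation}\label{w}
w+2t\ge2a,\qquad\deg D+2|T_1|\le6.
\end{equation}
Lift this representation of $\bar e$ to a representation \eqref{rep} of $e$. Thus $h_p\in R\{\!\{z\}\!\}$ for $p$ in the finite set $P=Z\cup T\cup D$. The arc is constant modulo $\ep^4$, so $e$ lies in $E_0\otimes R$ modulo $\ep^4$. Hence
\begin{equation}\label{alpha}
|\alpha_p|\le|\ep|^4\qquad\text{for }p\in T\setminus T_1.
\end{equation}

If $\chi\le6$, put $U=E_0$. If $\chi\ge7$, let $U\subseteq E_0$ consist of the elements having a representation with poles bounded by $D+2T_1$, and with $h_p\in O_0$ at all cusps outside $S\cup D$. In the latter case Lemma \ref{poles} leaves only finitely many possibilities for $(D,S)$, so this pair is constant near a general point of $\{\pi=0\}$. In both cases, therefore, $\bar e$ and the reductions of the $\partial e/\partial t_i$ lie in $U$.

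The $e_\xi$ form a subspace of $\cF_0^*$ of dimension $\binom s2$, by Lemma \ref{basic}(iv) and the vanishing of $H^1(\tL^2)$. Let $\beta$ be the dimension of its intersection with $U$. Choose a direct summand $\Theta\subseteq\cF^*\otimes R$ of rank $\rk\cF-\binom s2+\beta$, containing $e$, whose reduction contains $U$ and spans $\cF_0^*$ together with the $e_\xi$.

Let $\Lambda=\bigoplus R\,\ep^{w_i}\partial/\partial y_i$. The vectors $\partial/\partial t_i$ span a direct summand of $\Lambda$ of corank $c$. Choose a complement $\Lambda'$, and put
$$\cK=\{B\in\Sym^2V[1/\pi]:\ \langle\Theta,\mu B\rangle=0,\ \ \langle e,(d\mu)B\rangle|_{\Lambda'}=0\}.$$
This space contains $q$. Since $\mu^*e=0$, counting equations and using \eqref{num} gives
\begin{equation}\label{lower}
\dim\cK\ge\max(1,\ N+1-\rho-c-\beta).
\end{equation}

Every $B\in\cK$ satisfies $|\mu B|\le|\ep|^2\|B\|$. Otherwise, scale $B$ so that $|\mu B|=|\ep|^2$ and $\|B\|<1$. By \eqref{riem}, the nonzero reduction of $\ep^{-2}\mu B$ would then be killed by every $e_\xi$ as well as by $\Theta$.

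It follows that the symbols of the elements of $\cK$ of norm at most $1$ form a complex vector space of dimension $\dim\cK$. Fix $B\in\cK$ with $\|B\|=1$ and symbol $b$. The bound on the components of $\mu B$ indexed by $T$ gives
\begin{equation}\label{bT}
b_1(p)=0\qquad\text{for }p\in T.
\end{equation}
Differentiating $\mu^*e=0$ gives $\langle e,(\partial\mu/\partial t_i)B\rangle=-\langle\partial e/\partial t_i,\mu B\rangle$, and $\partial e/\partial t_i$ lies in $\Theta$ modulo $\pi$. Therefore
\begin{equation}\label{small}
|\langle e,(d\mu)B\rangle|<|\ep|^2\qquad\text{on all of }\Lambda.
\end{equation}

\smallskip
\emph{Step 4: the derivative of $\mu$.} Let $X^\circ$ be the complement of $P$ in the formal completion of $X$, and define $\kappa_p$ by \eqref{kappa}. As $\mu^*e=0$, Serre duality gives a linear map $\psi:V\to H^0(X^\circ,A)$ such that $\psi^p(f)=\psi(f)-\kappa_p(f)$ is regular at $p$ for each $p\in P$. Writing $B=\sum f_i\otimes f_i'$, put
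$$M=\sum f_i\otimes\psi(f_i'),\qquad M^p=\sum f_i\otimes\psi^p(f_i').$$
We may add a common element of $(V\otimes W)[1/\pi]$ to $M$ and all the $M^p$. We claim that, after doing so, $M$ is thin and $M^p$ satisfies \eqref{nu} at every cusp.

A first-order deformation of $(X,T,L)$ over $R$ is obtained from a datum $\delta$ of the following kind. We vary $u_p,v_p$ by $\dot u_p,\dot v_p\in R$. We then change the gluing to $X^\circ$ at each $p\in P$ by a differential operator $D_p$ of order at most one, with coefficients in $R\{\!\{z\}\!\}$. Put
$$\Psi(\delta)=\sum_{p\in P}\Res_p\big((D_p\otimes1)M\big)(z,z)-\sum_{p\in Z}(\dot u_p\nu_u+\dot v_p\nu_v)(M^p).$$

Suppose that the deformation is tangent to $Y$, so that each $f\in V$ extends. Its variations $\dot f^p$ at $p$ and $\dot f^\circ$ on $X^\circ$ satisfy $\dot f^p=\dot f^\circ+D_pf$. At a smooth point $\dot f^p$ is regular. At a cusp it is congruent to $\dot u_p\partial_uf+\dot v_p\partial_vf$ modulo $\widehat O$. Extend $e$ by keeping the $h_p$ and $\alpha_p$ fixed. The variation of $\langle e,\mu B\rangle$ is then
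$$2\sum_{p,i}\Res_p\big(\dot f_i^p\,\kappa_p(f_i')\big)=2\Psi(\delta),$$
as one sees by writing $\kappa_p=\psi-\psi^p$ and applying the residue theorem to $\dot f_i^\circ\psi(f_i')$. This extension of $e$ differs from the constant one by an integral functional, and the choice of extension of $B$ is irrelevant because $\mu^*e=0$. So $2\Psi(\delta)$ differs from $\langle e,(d\mu)B\rangle(\delta)$ by at most $|\mu B|$. If $\delta$ is divisible by $\ep^4$, it differs by at most $|\ep|^6$.

With an element of $V\otimes W$ in place of $M$ and the $M^p$, the formula for $\Psi$ is the Petri pairing, which cuts out the tangent space to $Y$. By Lemma \ref{basic}(iii), there are data $\delta_1,\dots,\delta_{as}$ with all $\dot u_p=\dot v_p=0$ which are dual to a basis of $V\otimes W$. Modify $M$ so that $\Psi(\delta_i)=0$ for all $i$.

Now let $\delta$ be any datum divisible by $\ep^4$, with all $\dot v_p\in\ep^6R$. Subtracting multiples of the $\delta_i$ with coefficients in $\ep^4R$ makes it tangent to $Y$, without changing $\Psi(\delta)$. The resulting tangent vector lies in $\Lambda$. Indeed, the arc is constant modulo $\ep^4$, so the value of $dv_p$ on any datum is congruent to $\dot v_p$ modulo $\ep^4$, and we apply this to $\delta/\ep^4$. By \eqref{small} we conclude that $|\Psi(\delta)|<|\ep|^2$.

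Varying the $D_p$ shows that $M$ is thin. Varying $\dot u_p$ and $\dot v_p$ gives \eqref{nu}. This proves the claim.

\smallskip
\emph{Step 5: the symbols of $M$ vanish.} For $p\in P\setminus T$ we have $M-h_p(z_2)B=M^p$, and $M^p$ is thin. For $p\in T$ we have
$$M-h_p(z_2)B=M^p+\frac{\phi(z_1)}{z_2^2},\qquad\phi(z_1)=\alpha_p\,\partial_2B(z_1,0)=\sum_n\phi_nz_1^n.$$
In the variables $z=z_2$ and $\eta$, the polar part of this expression is
\begin{equation}\label{polar}
\phi'(\eta)/z+\phi(\eta)/z^2.
\end{equation}
Thinness gives $|\phi_n|<|\ep|^{-2}$ for $n\le2$, and for $n\ge3$ we have $|\ep|^{n-1}|\phi_n|\le\max(1,\|M\|)$. If $p\notin T_1$, then \eqref{alpha} and $\|B\|=1$ improve the last bound to $|\ep|^2$. In that case \eqref{polar} contributes to none of the symbols below.

We first show that $\|M\|<1$. Suppose not, and choose $\theta\in R$ with $\|\theta M\|=1$. The coefficient of $\eta^j$ in $\sym(\theta M)$ is a rational section of $K^{j+1}$, regular outside $P$. By Lemma \ref{local}(i) and the bounds on the $\phi_n$, the symbol of $\theta(M-h_pB)$ is regular at $p\notin T_1$, and has at most a simple pole at $p\in T_1$.

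Using \eqref{bT}, the coefficient of $\eta^2$ therefore has at most $t\le4$ poles, whereas $\deg K^3=-6$. For $j\ge3$ there are at most $6$ poles by \eqref{w}, whereas $\deg K^{j+1}\le-8$. So $\sym(\theta M)=0$, a contradiction.

Thus $\|M\|<1$, and the symbol of $M-h_pB$ is $-\bar h_pb$. It follows that
\begin{equation}\label{hb}
\bar h_pb\text{ is regular for }p\notin T_1,\text{ and has at most a simple pole for }p\in T_1.
\end{equation}

Next, a local trivialization of $A\otimes L^{-1}$ allows us to form $M^-$. Changing the trivialization multiplies $M^-$ by a unit, up to an error whose norm $\|\cdot\|_-$ is at most $|\ep|\,\|M\|<|\ep|$. So for $\theta\in R$ with $\|\theta M^-\|_-\le|\ep|$, the coefficients of $\sym_-(\theta M^-)$ are well-defined rational sections of the $K^{j+1}$ with $j\ge3$. They are regular outside $P$.

We bound their poles. The term $(h_pB)^-=(h_p(z_2)-h_p(z_1))B$ has symbol $-\eta\bar h_p'b$. By \eqref{hb}, this has at most a double pole at $p\in T_1$, at most a simple pole at the other points of $D$, and no pole elsewhere. At $p\in T_1$, the antisymmetrization of \eqref{polar} has at most a double pole, up to terms of norm $\|\cdot\|_-<|\ep|$. The regular parts contribute no poles, by Lemma \ref{local}(ii) in the case of a cusp. Once again there are at most $6$ poles on a bundle of degree at most $-8$, so the symbol vanishes. Hence $\|M^-\|_-<|\ep|$.

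At $p\in S$, it follows that $\sym_-((M^p)^-)=\eta\bar h_p'b$. We have $\bar h_p'(0)\ne0$ by the definition of $S$. Lemma \ref{local}(ii) now gives
\begin{equation}\label{cond}
\ell_p(b(p))=\ell'_p(b(p))=0\qquad\text{for all }p\in S.
\end{equation}

\smallskip
\emph{Step 6: counting conditions.} Suppose that $\chi\le6$. Then $b_k=0$ for $k\ge3$, and \eqref{cond} says that $b_1$ and $b_2$ vanish on $S$. We have $a\ge\chi+1$, and $t=4$ is possible only when $a=2\chi$. So \eqref{w} gives $w\ge2\chi-4$. Thus $b=0$, a contradiction.

Suppose that $\chi\ge7$. By \eqref{bT}, \eqref{hb} and the minimality of $D$, the section $b_1$ vanishes on $D+T_1$. If $t=4$, then $T$ is empty, and we also record that $b_3$ vanishes at one point of $D$. These conditions define a space $\cP$ of dimension $N-t'$, where $t'=t$ for $t\le3$, and $t'=5$ for $t=4$. In every case
$$\max(2t,1)\le t'+3.$$

The immersion of Step 1 has codimension $c$. So there are $m=w-c$ cusps in $S$ whose parameters $(\bar u_p,\bar v_p)$ vary independently, and we may take these parameters to be general. By \eqref{w} we have $m\ge a-4$, and also $2\chi-9\ge a-9$. Applying the lemma below to \eqref{cond}, we get
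\begin{equation}\label{upper}
\dim\cK\le\max\big(0,\ N-t'-(w-c)-(a-9)\big).
\end{equation}

It remains to bound $\beta$. The functional $e_\xi$ has a representation with $\alpha=0$ and no poles, in which $h_p\notin O_0$ exactly when $\xi_p\ne0$. If $e_\xi\in U$, uniqueness of representations confines these cusps to $S\cup D$, a set of at most $w+t$ points. By Lemma \ref{support}, a nonzero such $\xi$ has $\xi_p\neq0$ at no fewer than $2a$ cusps. Therefore
$$\beta\le\max(0,w+t-2a+1)\le w-2a+\max(2t,1).$$
Since $\rho,c\le a-4$, this gives
$$\rho+c+\beta\le(w-c)+3(a-4)-2a+t'+3=t'+(w-c)+(a-9).$$
So \eqref{upper} contradicts \eqref{lower}.
\end{proof}

\begin{lem}
Let $\cP=\bigoplus_{k\ge1}\cP_k$ be finite-dimensional, where $\cP_k$ is the space of sections of a line bundle on $\PP^1$. Let $n_k=\dim\cP_k$, and suppose that $n_1\ge n_2$. Fix $m$ distinct points $p$, with trivializations of the bundles at each. For general $(\bar u_p,\bar v_p)$, the functionals $\ell_p(b(p))$ and $\ell'_p(b(p))$ on $\cP$ have rank at least
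$$\min\big(\dim\cP,\ m+\min(m,n_2)\big).$$
\end{lem}

\begin{proof}
Rank can only drop under specialization. Set $\bar u_p=\bar v_p=0$ at the first $\min(m,n_1)$ points. The functionals there become $b_1(p)$ and $b_2(p)$. This proves the lemma if $m\le n_1$, and otherwise gives all of $\cP_1^*\oplus\cP_2^*$.

Assign the next $n_3$ points to $k=3$, the next $n_4$ to $k=4$, and so on for as long as points remain. At the points assigned to $k$, take parameters $(\theta_k^4u_k,\theta_k^6v_k)$, where $\lambda_k$ or $\lambda_k'$ is nonzero at $(u_k,v_k)$. This is possible by Lemma \ref{bern}. Let $\theta_3,\theta_4,\dots$ tend to zero in this order. Modulo $\cP_1^*\oplus\dots\oplus\cP_{k-1}^*$, a suitable multiple of $\ell_p$ or $\ell_p'$ tends to $b_k(p)$, because its later coefficients have larger weight. So each assigned point raises the rank by one.
\end{proof}

\section{Conclusion of the main theorems}

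We return to smooth curves, and write $Q^r_d(C)=\PP(\ker\mu)$ for the scheme of pairs consisting of $L\in W^r_d(C)$ and a quadric containing the image of $C$.

\begin{thm}\label{petri}
Let $C$ be a general curve of genus $g$, and suppose that $0\le\rho<r-2$. Then $\mu$ is transverse at every point of $W^r_d(C)$. Equivalently, $Q^r_d(C)$ is empty or smooth of pure dimension
$$\rho+\Delta-1=\tfrac12(r-1)(2d-2g-r)-1.$$
Moreover, $H^1(C,f^*T_Q)=0$ for every nondegenerate map $f$ of degree $d$ from $C$ to a smooth quadric $Q\subset\PP^r$.
\end{thm}

\begin{proof}
Let $C_0$ be a rational curve with $g$ cusps at algebraically independent points. Take an algebraic miniversal deformation of $C_0$. Its base has dimension $3g-3$ and dominates $\mathcal M_g$. The relative compactified Jacobian $\overline J$ in degree $d$ is proper over the base \cite{AK}. Since the singularities are planar, $\overline J$ is smooth of dimension $4g-3$ along the fiber over $C_0$ \cite{FGS}. Let $\mathcal W\subseteq\overline J$ be the locus where $h^0\ge a$.

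Suppose that transversality fails on the general curve. By Lemma \ref{trans}(i) and generic smoothness, it then fails on the total space $\mathcal W$, along an irreducible subvariety dominating the base. Let $\Sigma^*$ be the closure of this subvariety. It has dimension at least $3g-3$, and contains a torsion-free sheaf on $C_0$. Let $T$ be the set of cusps where this sheaf is not locally free. The sheaf is the pushforward of a line bundle $L_0$ on the partial normalization $X_0$ at $T$, so we are in the situation of Notation \ref{cusp}.

Pinching the marked points to cusps and pushing forward gives a map of germs $J\to\overline J$. The origin is isolated in its fiber, so the map is finite, and its image has codimension $3|T|$. Since $\overline J$ is smooth, the preimage of $\Sigma^*$ contains an irreducible germ $\Sigma\subseteq Y$ of dimension at least $3g-3-3|T|$. As $\dim Y=3g-3-3|T|+\rho$, its codimension $c$ is at most $\rho$. Every point of $\Sigma$ carries a quadratic relation. If $a>2\chi$, this contradicts Theorem \ref{calc}(i).

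Suppose that $a\le2\chi$. Near our sheaf, $\mathcal W$ is cut out by $as$ equations which pull back to those of $Y$, so $\mathcal W$ is smooth there. We check that $\mu$ extends over this neighborhood. The nearby curves have only nodes and cusps. At such a point, the symmetric square of a nonfree torsion-free module of rank one is an extension of the normalization by a module of length one. At a cusp it is the symmetric part of
$$\CC[[z_1,z_2]]/(z_1^2-z_2^2,\ z_1^3-z_2^3)=\CC[[\sigma,\eta]]/(\sigma\eta,\eta^3),$$
namely $\CC[[\sigma]]\oplus\CC\eta^2$. So the symmetric square of the universal sheaf has constant Hilbert polynomial, and is flat over $\mathcal W$. It has no $H^1$ because $\chi\ge1$. Its direct image is thus a vector bundle receiving a map from $\Sym^2V$, and the pullback of this map to $Y$ is the map $\mu$ of Theorem \ref{calc}.

It follows that $\mu$ is nowhere transverse along $\Sigma$. This contradicts Theorem \ref{calc}(ii), unless $a=2\chi$, $\rho=a-4$ and $T$ is nonempty.

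In that remaining case, forget one marked point. This gives a smooth map $Y\to Y'$ of relative dimension one, and replaces $(g,\rho,\Delta)$ by $(g-1,\rho-1,\Delta+1)$. Intersect $\Sigma$ with a section through the origin. We obtain a germ in $Y'$ of codimension at most $\rho$ along which the new map $\mu$ has a kernel. By \eqref{num}, $\Delta+1=2-\chi-\rho\le-\rho$. Lemma \ref{trans}(ii) shows that the new map is nowhere transverse along this germ, contradicting Theorem \ref{calc}(ii) for $Y'$.

For the last assertion, the scheme of nondegenerate maps $C\to Q$ is a torsor under the projective orthogonal group over the locus of smooth quadrics in $Q^r_d(C)$. So it is smooth of dimension $\rho+\Delta-1+\binom a2=(a-2)\chi$. This number is $\chi(f^*T_Q)$, and therefore $H^1(f^*T_Q)=0$.
\end{proof}

The dimension statement of the strong maximal rank conjecture for quadrics is a formal consequence.

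\begin{thm}\label{smrc}
Let $C$ be general and $0\le\rho<r-2$. The determinantal subscheme of $W^r_d(C)$ on which $\Sym^2H^0(L)\to H^0(L^2)$ fails to have maximal rank is normal and Cohen--Macaulay, and each of its components has dimension
$$\rho-1-\left|\tbinom{r+2}2-(2d+1-g)\right|.$$
In particular, if this number is negative, then the map has maximal rank for every $L$.
\end{thm}

\begin{proof}
Let $\Sigma$ be the subscheme. Put $\widetilde\Sigma=\PP(\ker\mu)$ if $\Delta\le0$, and $\widetilde\Sigma=\PP(\ker\mu^*)$ otherwise. Transversality is symmetric in $\mu$ and $\mu^*$, so $\widetilde\Sigma$ is empty or smooth of pure dimension $\rho-1-|\Delta|$. It surjects onto $\Sigma$, whose components have at least this dimension. So $\Sigma$ has the expected codimension, and is Cohen--Macaulay because it is determinantal.

The fibers of $\widetilde\Sigma\to\Sigma$ are projective spaces. The components of $\widetilde\Sigma$ thus have disjoint images, and each dominates a component of $\Sigma$. It follows that the fibers have positive dimension only in codimension at least two in $\Sigma$. Elsewhere the map is an isomorphism, so Serre's criterion gives normality.
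\end{proof}

Transversality also bounds the corank of $\mu$, which lets us treat higher degrees even for series that are not quadratically normal.

\begin{thm}\label{higher}
Let $C$ be general, $0\le\rho<r-2$ and $\Delta\ge0$. For every $L\in W^r_d(C)$ and every $n\ge3$, the map $\Sym^nH^0(L)\to H^0(L^n)$ is surjective. If moreover $\Delta\ge\rho$, then every $L\in W^r_d(C)$ is projectively normal.
\end{thm}

\begin{proof}
Put $V=H^0(L)$. By \eqref{num} we have $s\le(a-1)/2$, so Theorem \ref{green} reduces the first assertion to the case $n=3$.

Let $k$ be the dimension of the cokernel of $\mu$ at $L$. If $k>0$, Theorem \ref{petri} gives a bilinear map $\CC^{\Delta+k}\times\CC^k\to\CC^\rho$ without zero divisors. This induces a finite map $\PP^{\Delta+k-1}\times\PP^{k-1}\to\PP^{\rho-1}$, so $\Delta+2k-1\le\rho$. In all cases, then, $k\le(a-3)/2$.

Suppose that $0\ne e\in H^0(L^3)^*$ kills $\Sym^3V$. Let $V'$ be the space of $f\in V$ such that $e$ kills $f\cdot H^0(L^2)$. Then $\dim V'\ge a-k\ge\max(s+2,3)$. By Theorem \ref{green}, $e$ kills $H^0(L^3(-D))$, where $D$ is the base divisor of $V'$. Replace $D$ by a minimal subdivisor with this property, of degree $\tau\ge1$.

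Extend $e$ to a functional on $L^3|_D$, and multiply it by a section of $L$ which is nowhere zero on $D$. By minimality this gives a nondegenerate symmetric form on $L|_D$, for which the image of $V$ is isotropic. So $D$ imposes $j\le\tau/2$ conditions on $V$, with $a-j\ge\dim V'\ge3$. By \eqref{elem}, this contradicts Theorem \ref{farkas}.

The last assertion now follows from Theorem \ref{smrc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980).

\bibitem{AF} M.~Aprodu and G.~Farkas, \emph{Koszul cohomology and applications to moduli}, Clay Math. Proc. 14 (2011).

\bibitem{AC} E.~Arbarello and M.~Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. 56 (1981).

\bibitem{BF} B.~Bakker and G.~Farkas, \emph{The Mercat conjecture for stable rank 2 vector bundles on general curves}, Amer. J. Math. 140 (2018).

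\bibitem{Ba} E.~Ballico, \emph{Embeddings of general curves in projective spaces: the range of the quadrics}, arXiv:1109.0476.

\bibitem{CGZ} E.~Cotterill, A.~Alonso Gonzalo and N.~Zhang, \emph{The strong maximal rank conjecture and higher rank Brill--Noether theory}, J. London Math. Soc. 104 (2021).

\bibitem{EH} D.~Eisenbud and J.~Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).

\bibitem{FGS} B.~Fantechi, L.~G\"ottsche and D.~van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. 8 (1999).

\bibitem{Fa} G.~Farkas, \emph{Higher ramification and varieties of secant divisors on the generic curve}, J. London Math. Soc. 78 (2008).

\bibitem{FJP} G.~Farkas, D.~Jensen and S.~Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, arXiv:2005.00622.

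\bibitem{FJP13} G.~Farkas, D.~Jensen and S.~Payne, \emph{The non-abelian Brill--Noether divisor on $\overline{\mathcal M}_{13}$ and the Kodaira dimension of $\overline{\mathcal R}_{13}$}, arXiv:2110.09553.

\bibitem{FP} G.~Farkas and M.~Popa, \emph{Effective divisors on $\overline{\mathcal M}_g$, curves on K3 surfaces, and the slope conjecture}, J. Algebraic Geom. 14 (2005).

\bibitem{Fe} S.~Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing}, J. Reine Angew. Math. 765 (2020).

\bibitem{Gi} D.~Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982).

\bibitem{Gr} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984).

\bibitem{GL} M.~Green and R.~Lazarsfeld, \emph{On the projective normality of complete linear series on an algebraic curve}, Invent. Math. 83 (1986).

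\bibitem{HO} D.~Helm and B.~Osserman, \emph{Flatness of the linked Grassmannian}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem{JP} D.~Jensen and S.~Payne, \emph{Tropical independence II: the maximal rank conjecture for quadrics}, Algebra Number Theory 10 (2016).

\bibitem{La} E.~Larson, \emph{The maximal rank conjecture}, arXiv:1711.04906.

\bibitem{Li} C.~Lian, \emph{General curves on smooth quadric hypersurfaces}, arXiv:2611.23141.

\bibitem{LOTZ} F.~Liu, B.~Osserman, M.~Teixidor i Bigas and N.~Zhang, \emph{The strong maximal rank conjecture and moduli spaces of curves}, Algebra Number Theory 18 (2024).

\bibitem{Ro} V.~Robu, \emph{The stratified and the strong maximal rank conjecture in $\PP^3$ and $\PP^4$}, arXiv:2605.24612.

\bibitem{Te} M.~Teixidor i Bigas, \emph{Injectivity of the symmetric map for line bundles}, Manuscripta Math. 112 (2003).

\bibitem{Wa} J.~Wahl, \emph{The Jacobian algebra of a graded Gorenstein singularity}, Duke Math. J. 55 (1987).

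\end{thebibliography}
\end{document}
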